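# Semidefinite code bounds have the rate of the Delsarte bound at large distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gijswijt, Mittelmann and Schrijver defined semidefinite upper bounds $A_k(n,d)$ for the size of a binary code of length $n$ and minimum distance $d$, based on sets of at most $k$ words. The case $k=2$ is the Delsarte bound, and $k=4$ is their quadruple bound. We prove that for every $k$ there is a $\delta_k<\frac12$ such that
$$A_k(n,\lceil\delta n\rceil)=e^{o(n)}A_2(n,\lceil\delta n\rceil)\qquad\text{whenever }\delta_k<\delta<\tfrac12 .$$
This determines the exact exponential rate of the quadruple bound, and of each fixed level of the Lasserre hierarchy, on an interval of relative distances.

The proof lifts an almost optimal solution of Delsarte's program to sets of $k$ words. The obvious lift, a product over pairs, need not be positive semidefinite. We repair it by adding a second, much smaller solution with randomly perturbed pair weights.

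## 1. Introduction

We write binary words as elements of $\{\pm1\}^n$, so that words $u,v$ at Hamming distance $d$ have inner product $\langle u,v\rangle=n-2d$. The largest size of a code of length $n$ with minimum distance at least $d$ is denoted by $A(n,d)$. Throughout,
$$d=\lceil\delta n\rceil,\qquad \tau:=1-2\delta,$$
and rates are measured with natural logarithms.

The growth rate of $A(n,d)$ is unknown for every $\delta\in(0,\frac12)$. As $\tau\to0$, the Gilbert–Varshamov lower bound is $(\frac12+o(1))\tau^2$, while the upper bound of McEliece, Rodemich, Rumsey and Welch [10] is $(\frac12+o(1))\tau^2\ln(1/\tau)$. The latter comes from Delsarte's linear program [4]. It was recently improved by OpenAI [12] and by Alrabiah and Guruswami [1]. Salmon [14] then determined the exact rate $R_{\rm LP}(\delta)$ of Delsarte's program, in terms of elliptic integrals. So further progress needs a stronger relaxation.

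The standard candidates are semidefinite programs on triples (Schrijver [16], Laurent [9]), on quadruples (Gijswijt, Mittelmann and Schrijver [6]), and on larger sets of words. They belong to the hierarchy $A_k(n,d)$ of [6], a version of Lasserre's hierarchy [8]. For small lengths they often beat the Delsarte bound; for instance, $A_4$ proves $A(20,8)=256$. Their asymptotic analysis has remained open (cf. Coregliano, Jeronimo and Jones [3]). We carry it out for all fixed $k$ when the distance is large.

**Theorem 1.** *For every $k\ge2$ there is a $\delta_k<\frac12$ such that for all $\delta\in(\delta_k,\frac12)$,*
$$\lim_{n\to\infty}\frac1n\ln A_k(n,\lceil\delta n\rceil)=R_{\rm LP}(\delta).$$

So on this interval the constraints on $k$ words give no exponential gain, however small, over the constraints on pairs. The same follows for the bounds of [16] and [9], which lie between $A_4$ and $A_2$. The number $\delta_k$ given by the proof tends to $\frac12$ as $k$ grows. The theorem makes no claim for smaller $\delta$ or for $k$ growing with $n$, and it does not determine the rate of $A(n,d)$ itself.

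We start from a solution $g$ of Delsarte's program, and give a set of words a weight proportional to the product of $g$ over its pairs. This is the analogue of the moments used by Feige and Krauthgamer [5] and by Meka, Potechin and Wigderson [11] for cliques in random graphs. In that setting, by an argument of Kelner, such moments stop being positive semidefinite far below the two-point bound. They were corrected in degree four in [7], [13], and in general by pseudo-calibration [2].

Our correction is different. We introduce a quadratic form $\Phi$, and show that the negative part of the product solution is exponentially small compared with $\Phi$. We then construct a second solution that dominates $\Phi$, up to a loss that we can afford. Its objective value is exponentially too small, but this is harmless. In the average of the two solutions, the first supplies the objective value and the second supplies the positivity.

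The lifting (Theorem 2) is proved from scratch. Salmon's result is used to obtain a suitable $g$.

## 2. The bound $A_k(n,d)$

We recall the definition from [6]. Consider real functions $x$ on sets of at most $k$ words, with $x(\emptyset)=1$, that vanish on all sets of minimum distance less than $d$. For a code $S$ of size at most $k$, the matrix $M_S(x)$ has entries $x(S'\cup S'')$. Its indices run over the codes $S'\supseteq S$ with $|S|+2|S'\setminus S|\le k$. Then $A_k(n,d)$ is the maximum of $\sum_u x(\{u\})$, subject to all $M_S(x)$ being positive semidefinite. One has $A(n,d)\le A_k(n,d)\le A_2(n,d)$, and $A_2(n,d)$ is the Delsarte bound.

Let $E$ be the set of words with an even number of entries $-1$. The symbol $\mathbb E$ denotes the average over independent uniform elements of $E$. A function $f$ on $E\times E$ is a *radial kernel* if $f(u,v)$ depends only on $\langle u,v\rangle$. It acts on functions by $H\mapsto\mathbb E_vf(\cdot,v)H(v)$, and $\|f\|_{\rm op}$ is the norm of this operator.

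Call a pair $u,v\in E$ *admissible* if
$$-\tau^{5/6}n\le\langle u,v\rangle\le\tau n .$$
A set or tuple of words of $E$ is admissible if all its pairs are. An admissible tuple has distinct entries, and these form a code of minimum distance at least $d$.

**Theorem 2.** *For every $r\ge1$ there is a $\tau_r>0$ such that the following holds for $0<\tau<\tau_r$ and all sufficiently large $n$. Let $m$ be an integer with $\tau^2n/5\le m\le\tau^2n$, and put $N:=\tau^{-m}$. Let $g$ be a radial kernel such that*
$$\tfrac12\le g\le\tfrac32\text{ on admissible pairs},\qquad g=0\text{ on all other pairs},\qquad\|g-1\|_{\rm op}\le\frac1{nN}.\tag{1}$$
*Then there is a function $x$ on sets of words, vanishing on nonadmissible sets, such that $x(\emptyset)=1$, $\sum_ux(\{u\})\ge N/2$, and the matrix $(x(I\cup J))_{|I|,|J|\le r}$ is positive semidefinite.*

For $r=k$, each $M_S(x)$ is a principal submatrix of this matrix. So the conclusion implies $A_k(n,d)\ge N/2$.

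## 3. Preliminaries

### 3.1. Notation

We fix $r$. We always assume that $\tau$ is small enough in terms of $r$, and that $n$ is large enough in terms of $r$ and $\tau$. Put $[r]:=\{1,\dots,r\}$ and
$$\rho:=\tau^{2/3},\qquad\sigma:=\tau^{4/3},\qquad\beta:=N^{-1/(50r)} .$$
So $\sigma<\tau<\rho$, $\rho^2=\sigma$ and $\rho\sigma=\tau^2$.

Constants, including those in $O(\cdot)$, depend only on $r$. We write $X\lesssim Y$ if $X\le C^mY$ for a constant $C$. Thus $n^{O(1)}\lesssim1$ and $e^{O(\tau^2n)}\lesssim1$. We will use two comparisons of scale:

- Since $N=\tau^{-m}$, any fixed positive power of $N$ exceeds any fixed $C^m$.
- Since $\ln N\le\tau^2n\ln(1/\tau)$, the number $e^{\sigma n}$ exceeds any fixed power of $N$.

Moreover, for an admissible pair $u,v$ and complex $\varphi=O(\sigma)$,
$$|\varphi\langle u,v\rangle|=O(\tau^{1/6}m).\tag{2}$$

### 3.2. Kernels on even words

For $X\subseteq[n]$ let $\chi_X(u):=\prod_{i\in X}u_i$. Define
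$$Z_j(u,v):=\sum_{|X|=j}\chi_X(u)\chi_X(v),\qquad K_\zeta(u,v):=\prod_{i=1}^n(1+\zeta u_iv_i)=\sum_{j=0}^n\zeta^jZ_j(u,v).$$
Here $Z_j$ is a Krawtchouk polynomial, of degree $j$ in $\langle u,v\rangle$.

On $E$ we have $\chi_X=\chi_{[n]\setminus X}$. Apart from this repetition, the $\chi_X$ form an orthonormal basis. Hence
$$\sum_{X\subseteq[n]}|\mathbb E\,H\chi_X|^2=2\,\mathbb E|H|^2.\tag{3}$$

For $|X|=j\le n/2$, the function $\chi_X$ is an eigenfunction of any radial kernel $f$. Call the eigenvalue $f_j$. For $j<n/2$ one has $\binom njf_j=\mathbb E\,fZ_j$. With $\|f\|_2^2:=\mathbb E|f|^2$, Parseval's identity gives
$$|f_j|\le2\|f\|_2\tbinom nj^{-1/2}.\tag{4}$$
The *truncation* of $f$ at $J<n/2$ is $\sum_{j\le J}f_jZ_j$.

We write $\succeq$ for the positive semidefinite order. Entrywise products and tensor products of positive semidefinite kernels are positive semidefinite, and they are monotone in each factor.

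### 3.3. Polynomials

Let $P$ be a polynomial in $O(1)$ variables, of degree at most $J$ in each, with values in a space with a positive semidefinite inner product. For complex $y$ with all $y_i=O(1)$,
$$\|P(y)\|^2\le C^{J+1}\cdot\big(\text{the average of }\|P\|^2\text{ over the real cube with sides }[-1,1]\big).\tag{5}$$
Indeed, expand $P$ in products of Legendre polynomials and apply Cauchy–Schwarz. The Legendre polynomial of degree $j$ has mean square $1/(2j+1)$ on $[-1,1]$, and modulus at most $(2|y|+1)^j$ at $y\in\mathbb C$.

## 4. Finding a flat solution of Delsarte's program

In this section we derive Theorem 1 from Theorem 2. For $R\ge0$, let $\mathcal V_R$ be the set of subharmonic functions $V$ on $\mathbb C$ satisfying
$$V(\lambda)\le\min\big\{|\operatorname{Re}\lambda|,\ R+\ln\max(|\cosh\lambda|,|\sinh\lambda|)\big\}.$$
Let $V_R$ be the upper semicontinuous envelope of their supremum, and put
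$$c(R):=\inf_{\xi>0}\ \sup_{\eta\in\mathbb R}\ V_R(\xi+i\eta)/\xi .$$
Salmon [14, Section 3] shows that $c(R)<\tau$ implies $R_{\rm LP}(\delta)\ge R$. He proves his Theorem 1.1 by solving this obstacle problem and matching the resulting lower bound with an upper bound. We use his result in the following form.

**Theorem (Salmon [14]).** *For $0<\delta<\frac12$, the limit $R_{\rm LP}(\delta)=\lim\frac1n\ln A_2(n,\lceil\delta n\rceil)$ exists and equals $\sup\{R\ge0: c(R)<\tau\}$.*

As $c$ is nondecreasing, $c(R)<\tau$ holds for every $R\in[0,R_{\rm LP}(\delta))$. The next proof is Salmon's mass concentration argument combined with duality. The point is that his argument does not need the Krawtchouk coefficients to be nonnegative.

**Proposition 1.** *Let $0\le R<R_{\rm LP}(\delta)$ and let $n$ be large. Then there is a radial kernel $h$ on the full cube $\{\pm1\}^n$, of operator norm at most $e^{-Rn}$, such that $h(u,v)=-1$ if $\langle u,v\rangle>\tau n$ and $|h(u,v)|\le\frac12$ otherwise.*

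**Proof.** Let $\mu$ be the distribution of $y=\langle u,v\rangle/n$ for uniform $u,v\in\{\pm1\}^n$. View $p_j:=Z_j/\binom nj$ as a function of $y$. The eigenvalues of $h$ are the numbers $\int hp_j\,d\mu$, for $0\le j\le n$.

The functions $h$ satisfying the pointwise conditions form a compact convex set. Suppose none of them has all eigenvalues in $[-e^{-Rn},e^{-Rn}]$. Then a separating hyperplane gives a real function $f=\sum_ja_jp_j$ with
$$\int_{y>\tau}f\,d\mu>\frac12\int_{y\le\tau}|f|\,d\mu+e^{-Rn}\sum_j|a_j| .$$
Normalize so that $\int|f|\,d\mu=1$. Then $\sum_j|a_j|\le e^{Rn}$ and $\int_{y>\tau}|f|\,d\mu>\frac13$. Consider
$$L(\lambda):=\int f(y)e^{n\lambda y}\,d\mu=\sum_ja_j(\cosh\lambda)^{n-j}(\sinh\lambda)^j .$$
These two expressions show that $\frac1n\ln|L|\in\mathcal V_R$.

Since $c(R)<\tau$, there are $\xi>0$ and $\tau'<\tau$, independent of $n$, such that $|L(\xi+i\eta)|\le e^{n\tau'\xi}$ for all real $\eta$. Now $L(\xi+i\eta)$ is a trigonometric polynomial in $\eta$, with coefficients $f(y)\mu(y)e^{n\xi y}$. So each coefficient has modulus at most $e^{n\tau'\xi}$. Hence
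$$\int_{y>\tau}|f|\,d\mu\le(n+1)e^{-n\xi(\tau-\tau')},$$
a contradiction for large $n$. ∎

**Proof of Theorem 1, assuming Theorem 2.** The upper bound follows from $A_k\le A_2$. For the lower bound take $r=k$. By Samorodnitsky [15], $R_{\rm LP}$ is at least the mean of the Gilbert–Varshamov rate and the first bound of [10]. Together with the upper bound of [10], this gives for small $\tau$
$$\tfrac15\tau^2\ln(1/\tau)<R_{\rm LP}(\delta)<\tau^2\ln(1/\tau).$$
Choose $R,R'$ with $\frac15\tau^2\ln(1/\tau)<R<R'<R_{\rm LP}(\delta)$, and put $m:=\lceil Rn/\ln(1/\tau)\rceil$. Then $m$ is in the range of Theorem 2, and $e^{Rn}\le N\le e^{Rn}/\tau$.

Take $h$ from Proposition 1, applied to $R'$. Let $g$ be obtained from $1+h$ by setting it to zero where $\langle u,v\rangle<-\tau^{5/6}n$, and then restricting it to $E$. By Hoeffding's inequality, the first step changes each eigenvalue by at most $\frac32e^{-\tau^{5/3}n/2}$. The second step at most doubles operator norms. As $R'$ and $\tau^{5/3}/2$ both exceed $R$, condition (1) holds for large $n$.

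So $A_k(n,d)\ge e^{Rn}/2$. Now let $R$ tend to $R_{\rm LP}(\delta)$. ∎

The rest of the paper proves Theorem 2.

## 5. Constructing the solution

### 5.1. Perturbing the pair weights

We would like to add to $g$ the positive semidefinite kernel
$$D:=\beta\sum_{j=0}^m\tau^jZ_j .$$
As $D$ does not vanish on nonadmissible pairs, we use a substitute.

**Proposition 2.** *There is a real radial kernel $q$ with $|q|\le\frac18$, vanishing unless $|\langle u,v\rangle|\le\tau n$, whose truncation at $m$ equals $D$.*

**Proof.** The inner products on $E$ are the integers in $[-n,n]$ congruent to $n$ modulo 4. Since $\tau n/m\ge1/\tau$, we can choose such integers $y_0,\dots,y_m\in[-\tau n,\tau n]$ in arithmetic progression, with difference at least $\tau n/m$. The probability $P_i$ that $\langle u,v\rangle=y_i$ is at least $e^{-\tau^2n}/(n+1)$.

The Lagrange interpolation polynomials $L_i$ for these nodes satisfy
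$$|L_i(y)|\le\frac{(|y|+\tau n)^m}{(\tau n/m)^m\,i!\,(m-i)!}\le(2e)^me^{\tau|y|}.$$
Viewed as radial kernels, they therefore have $\|L_i\|_2\lesssim1$. Also $\|D\|_2^2\le\beta^2(1+\tau^2)^n\lesssim\beta^2$.

Put $q(y_i):=\mathbb E[DL_i]/P_i$, and let $q$ be zero elsewhere. Then $\mathbb E[qP]=\mathbb E[DP]$ for each polynomial $P$ in $\langle u,v\rangle$ of degree at most $m$. So $q_j=D_j$ for $j\le m$. Finally $|q|\lesssim\beta$, and hence $|q|\le\frac18$. ∎

Define
$$W_{t,\varphi}(u,v):=\big(g(u,v)+tq(u,v)\big)e^{\varphi\langle u,v\rangle}.$$
This vanishes on nonadmissible pairs. For real $t,\varphi$ with $|t|\le2$ and $|\varphi|\le3\sigma$, it is positive on admissible pairs, and there $1\lesssim W_{t,\varphi}\lesssim1$ by (2). Write
$$g+tq=1+tD+h_t,\qquad\text{where }h_t:=g-1+t(q-D).\tag{6}$$

For $|t|\le2$ we have $\|h_t\|_2\le2$, as $q-D$ is an orthogonal projection of $q$. Since $\sum_{j\le m}\binom nj\le(5e/\tau^2)^m$, we also have $|D|,|h_t|\le e^{\sigma n}$ everywhere. Moreover
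$$|(h_t)_j|\le4N^{-1/3}\rho^j\qquad\text{for }0\le j\le\sigma n/3.\tag{7}$$
For $j\le m$ this holds because $|(h_t)_j|\le1/N=N^{-1/3}\rho^m$. For $j>m$, (4) gives
$$|(h_t)_j|\le4(j/n)^{j/2}=4\rho^j\big(j/(\sigma n)\big)^{j/2}.$$
The last factor decreases for $j\le\sigma n/e$, and at $j=m$ it is at most $\tau^{m/3}=N^{-1/3}$.

### 5.2. The functions $x_1$ and $x_2$

Let $M>0$ and $\pi\in[0,1]^r$. Let $t$ and $\varphi$ be real symmetric $r\times r$ matrices, with entries of modulus at most $2$ and $3\sigma$ respectively. For $S\subseteq E$ define
$$x_{M,\pi,t,\varphi}(S):=\Big(\frac M{|E|}\Big)^{|S|}\sum_{\gamma:S\to[r]}\ \prod_{u\in S}\pi_{\gamma(u)}\prod_{\{u,v\}\subseteq S}W_{t_{\gamma(u)\gamma(v)},\,\varphi_{\gamma(u)\gamma(v)}}(u,v),\tag{8}$$
where the last product is over pairs of distinct words. For $S\not\subseteq E$ the value is zero. We call $\gamma(u)$ the *colour* of $u$.

Let $x_1$ be the function (8) with $M=N$, $\pi=(1,0,\dots,0)$ and $t=\varphi=0$. That is,
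$$x_1(S)=\Big(\frac N{|E|}\Big)^{|S|}\prod_{\{u,v\}\subseteq S}g(u,v).$$

Let $x_2$ be the average of (8), for $M=\beta^3N$, over the following independent choices:

- $\pi$ is uniform in $[0,1]^r$;
- $t_{ii}=2$, and $t_{ij}$ is uniform in $[-1/r,1/r]$ for $i<j$;
- $\varphi_{ii}=3\sigma$, and $\varphi_{ij}$ is uniform in $[-\sigma/r,\sigma/r]$ for $i<j$.

By diagonal dominance, all these choices satisfy
$$t\succeq I,\qquad\varphi\succeq2\sigma I.\tag{9}$$

Our solution is $x:=(x_1+x_2)/2$. It vanishes on nonadmissible sets, and it satisfies $x(\emptyset)=1$ and $\sum_ux(\{u\})\ge N/2$. It remains to show that
$$Q_x(F):=\sum_{|I|,|J|\le r}F(I)F(J)\,x(I\cup J)\ge0$$
for every real function $F$. We fix $F$, and regard it as a symmetric function $F_s$ on $E^s$ for each $s\le r$, equal to zero on nonadmissible tuples.

### 5.3. Expanding the quadratic form

For a list of complex parameters $p=(t_{ij},\varphi_{ij})_{1\le i<j\le s}$, put
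$$F^p_s(u_1,\dots,u_s):=F_s(u_1,\dots,u_s)\prod_{i<j}W_{t_{ij},\varphi_{ij}}(u_i,u_j).$$
We omit $s$ when it is clear.

List $I\cap J$, $I\setminus J$ and $J\setminus I$ as tuples $z\in E^c$, $u\in E^a$ and $v\in E^b$. The quadratic form of the function (8) then becomes
$$\sum_{c,a,b}\sum_\gamma\frac{M^{c+a+b}\pi^\gamma}{c!\,a!\,b!}\ \mathbb E\Big[\frac{F^p(z,u)F^{p'}(z,v)}{W(z)}\prod_{i\in[a],\,j\in[b]}e^{\varphi_{ij}\langle u_i,v_j\rangle}\big(1+t_{ij}D+h_{t_{ij}}\big)(u_i,v_j)\Big].\tag{10}$$
Here $c+a\le r$ and $c+b\le r$. The function $\gamma$ colours the $c+a+b$ positions, and $\pi^\gamma$ is the product of the corresponding entries of $\pi$. The colours determine the lists $p,p'$, the parameters $t_{ij},\varphi_{ij}$ of the pair $u_i,v_j$, and the product $W(z)$ of the pair weights within $z$. The integrand is read as zero if $z$ is not admissible. Tuples with repeated words contribute zero, because $W_{t,\varphi}(u,u)=0$.

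Now multiply out the factors $1+t_{ij}D+h_{t_{ij}}$. This writes (10) as a sum of $O(1)$ *terms*. A term is specified by $c,a,b,\gamma$ and two disjoint edge sets $\Gamma,\Gamma'$ in the complete bipartite graph on $[a]\sqcup[b]$. The edges of $\Gamma$ carry $h_{t_{ij}}$, and those of $\Gamma'$ carry $t_{ij}D$.

## 6. Estimating the terms

In this section $\beta^3N\le M\le N$.

### 6.1. The form $\Phi_M$

Put $w(j):=\sigma^j+\beta\tau^j$ for $j\le m$, and $w(j):=\sigma^j$ for $j>m$. So
$$K_\sigma(u,v)+D(u,v)=\sum_{X\subseteq[n]}w(|X|)\chi_X(u)\chi_X(v).\tag{11}$$
For $H:E^s\to\mathbb C$ and $0\le c\le s$, define, with $a=s-c$,
$$\|H\|_c^2:=\mathbb E_{z\in E^c}\sum_{X_1,\dots,X_a\subseteq[n]}\ \prod_{i=1}^aw(|X_i|)\ \Big|\mathbb E_{u\in E^a}H(z,u)\prod_{i=1}^a\chi_{X_i}(u_i)\Big|^2 .$$
Then $\|H\|_s^2=\mathbb E|H|^2$, and $\|H\|_c^2\le4^s\,\mathbb E|H|^2$ by (3). Define
$$\Phi_M:=\sum_{0\le c\le s\le r}M^{2s-c}\operatorname*{avg}_p\|F_s^p\|_c^2,$$
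where $p$ is uniform in the real box given by $|t_{ij}|\le1/r$ and $|\varphi_{ij}|\le\sigma/r$.

This average over a small box controls all the parameters that we will meet.

**Proposition 3.** *If $p$ is complex, with $|t_{ij}|\le2$ and $\varphi_{ij}=O(\sigma)$, then $M^{2s-c}\|F_s^p\|_c^2\lesssim\Phi_M$.*

**Proof.** The function $F_s^p$ contains the factor $e^\ell$, where $\ell=\sum_{i<j}\varphi_{ij}\langle u_i,u_j\rangle$. Let $P^p$ be obtained by replacing $e^\ell$ by $\sum_{j<6rm}\ell^j/j!$. By (2), on admissible tuples the error in this factor is at most
$$e^{|\ell|}\Big(\frac{e|\ell|}{6rm}\Big)^{6rm}\lesssim\tau^{rm}=N^{-r}.$$
Hence
$$M^{2s-c}\|F^p_s-P^p\|_c^2\lesssim\mathbb E F_s^2\lesssim\Phi_M,\tag{12}$$
where the last step uses the summand of $\Phi_M$ with $c=s$. This holds both for the given $p$ and throughout the box.

Now $P^p$ is a polynomial of degree at most $6rm$ in each of the variables $rt_{ij}$ and $r\varphi_{ij}/\sigma$. So (5) gives $\|P^p\|_c^2\lesssim\operatorname{avg}_{p'}\|P^{p'}\|_c^2$, with $p'$ in the box. Applying (12) on both sides proves the proposition. ∎

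### 6.2. Products of the kernels $K_\zeta$

A path $u_i,v_j,u_{i'}$ in a bipartite graph creates an interaction between $u_i$ and $u_{i'}$. The next proposition separates these interactions from the rest of the kernel. They are the reason for introducing the parameters $\varphi_{ij}$.

**Proposition 4.** *There is a constant $B\ge1$ with the following property. Let $a,b\le r$, let $\alpha_i,\alpha'_j\in(0,\rho]$, and let $\zeta_{ij}\in\mathbb C$ satisfy $|\zeta_{ij}|\le8(\alpha_i\alpha'_j)^{1/2}$, for $i\in[a]$ and $j\in[b]$. Then there are complex numbers $\psi_{ii'},\psi'_{jj'}=O(\sigma)$ such that for all $H:E^a\to\mathbb C$ and $H':E^b\to\mathbb C$,*
$$\Big|\mathbb E\,H(u)H'(v)\prod_{i,j}K_{\zeta_{ij}}(u_i,v_j)\Big|^2\lesssim S_\alpha\Big(He^{\sum_{i<i'}\psi_{ii'}\langle u_i,u_{i'}\rangle}\Big)\,S_{\alpha'}\Big(H'e^{\sum_{j<j'}\psi'_{jj'}\langle v_j,v_{j'}\rangle}\Big),$$
*where*
$$S_\alpha(G):=\sum_{X_1,X_2,\ldots\subseteq[n]}\ \prod_i(B\alpha_i)^{|X_i|}\ \Big|\mathbb E\,G(u)\prod_i\chi_{X_i}(u_i)\Big|^2 .$$

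**Proof.** The kernel is a product, over the $n$ coordinates, of the function
$$f(y,y'):=\prod_{i,j}(1+\zeta_{ij}y_iy'_j)$$
on $\{\pm1\}^a\times\{\pm1\}^b$. For $P\subseteq[a]$ and $P'\subseteq[b]$, let $f[P,P']$ be the coefficient of $\prod_{i\in P}y_i\prod_{j\in P'}y'_j$ in its multilinear expansion. Put
$$\omega(P,P'):=\prod_{i\in P}\alpha_i^{1/2}\prod_{j\in P'}(\alpha'_j)^{1/2}.$$

The coefficient $f[P,P']$ is a sum over the bipartite graphs whose vertices of odd degree are those in $P$ and $P'$. Each graph contributes $O\big(\prod_i\alpha_i^{\deg(i)/2}\prod_j(\alpha'_j)^{\deg(j)/2}\big)$. So $f[P,P']=O(\omega(P,P'))$.

If $P'=\emptyset$, then $|P|$ must be even, and a graph with $l$ edges contributes $O(\rho^{l/2}\omega(P,\emptyset))$, where $l\ge|P|$. If also $P=\emptyset$, then a nonempty graph has at least four edges, each of weight $O(\rho)$. Hence
$$f[\emptyset,\emptyset]=1+O(\rho^4),\qquad f[P,\emptyset]=\begin{cases}O(\rho\,\omega(P,\emptyset))&\text{if }|P|=2,\\O(\rho^2\omega(P,\emptyset))&\text{if }|P|\ne0,2.\end{cases}\tag{13}$$
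The same holds with the two sides exchanged.

Put $\psi_{ii'}:=f[\{i,i'\},\emptyset]$ and $\psi'_{jj'}:=f[\emptyset,\{j,j'\}]$. These are $O(\rho^2)=O(\sigma)$. Let
$$\ell:=\sum_{i<i'}\psi_{ii'}y_iy_{i'}+\sum_{j<j'}\psi'_{jj'}y'_jy'_{j'},\qquad f^*:=fe^{-\ell}.$$
We estimate the coefficients of $f^*$. The norm $|G|:=\sum_{P,P'}|G[P,P']|/\omega(P,P')$ is submultiplicative, with $|f|=O(1)$ and $|\ell|=O(\rho)$. So $|f^*|=O(1)$ and $|f^*-f+f\ell|=O(\rho^2)$.

For $P\ne\emptyset$ we have
$$(f\ell)[P,\emptyset]=\sum_{|Q|=2}\psi_Q\,f[P\triangle Q,\emptyset]+\sum_{|Q'|=2}\psi'_{Q'}\,f[P,Q'].$$
By the estimates above, each summand other than the one with $Q=P$ is $O(\rho^2\omega(P,\emptyset))$. That summand occurs only if $|P|=2$, and then it equals $f[P,\emptyset](1+O(\rho^4))$. Together with (13), this gives
$$f^*[P,\emptyset]=O(\rho^2\omega(P,\emptyset)),$$
and likewise on the other side. Finally, $\ell=O(\rho^2)$ pointwise, so
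$$f^*[\emptyset,\emptyset]=f[\emptyset,\emptyset]-\sum\psi_{ii'}^2-\sum(\psi'_{jj'})^2+O(\rho^4)=1+O(\rho^4).$$

Consider the matrix $U$ with entries
$$U_{P,P'}:=\frac{f^*[P,P']}{B^{(|P|+|P'|)/2}\,\omega(P,P')}.$$
Its entry at $(\emptyset,\emptyset)$ is $1+O(\rho^4)$, and the other entries in that row and column are $O(\rho^2)$. The remaining block has norm at most $\frac12$ if $B$ is large. So $\|U\|\le1+O(\rho^4)$, and $\|U^{\otimes n}\|\lesssim1$ because $\rho^4\le\tau^2$.

Now write $f=e^\ell f^*$ in each coordinate, absorb the factors $e^\ell$ into $H$ and $H'$, and expand the factors $f^*$. The expectation becomes the bilinear form of $U^{\otimes n}$, evaluated at two vectors whose squared norms are the stated values of $S_\alpha$ and $S_{\alpha'}$. ∎

### 6.3. The bound for a term

**Proposition 5.** *Let $T$ be a term of (10), with edge sets $\Gamma,\Gamma'$. Let $\nu$ be the number of vertices covered by $\Gamma$, and $\nu'$ the number covered by $\Gamma'$ but not by $\Gamma$. Then*
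$$|T|\lesssim N^{-|\Gamma|/3}\,(M/\beta^2)^{\nu/6}\,\beta^{|\Gamma'|-\nu'/2}\,\Phi_M.\tag{14}$$

**Proof.** *Step 1: truncating.* Number the edges of $\Gamma$ by $l=1,\dots,|\Gamma|$, and put $J_l:=\lfloor3^{l-r^2-1}\sigma n\rfloor$. Then
$$J_l\le\sigma n/3,\qquad\sum_{l'<l}J_{l'}\le J_l/2+1,\qquad\ln\tbinom n{J_l}=J_l\big(\ln(1/\sigma)+O(1)\big).$$
For $l=1,2,\dots$ in turn, replace the kernel on edge $l$ by its truncation at $J_l$. We bound the error made at edge $l$, which joins $u_i$ and $v_j$, say.

By (4), the discarded kernel has operator norm at most $4\binom n{J_l}^{-1/2}$. Entrywise multiplication by $e^{\varphi_{ij}\langle u_i,v_j\rangle}$ increases this by a factor at most $e^{3\sigma n}$. Indeed, this exponential is a combination of the kernels $\chi_X(u_i)\chi_X(v_j)$, with coefficients of total modulus $e^{|\varphi_{ij}|n}$.

Again by (4), the truncated kernel on an earlier edge $l'$ is pointwise at most $4n\binom n{J_{l'}}^{1/2}$. All other factors between $u$ and $v$ are pointwise $e^{O(\sigma n)}$.

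Fix all words except $u_i$ and $v_j$. Then each of these other factors depends on at most one of the two. Apply the operator norm bound, and then Cauchy–Schwarz in the fixed words. This shows that the error is
$$\lesssim M^{c+a+b}\exp\big(-\tfrac14J_l\ln(1/\sigma)+O(\sigma n)\big)\big(\mathbb E|F^p|^2\ \mathbb E|F^{p'}|^2\big)^{1/2}\lesssim N^{2r}e^{-\sigma n}\Phi_M .$$
This is smaller than the right-hand side of (14), since $e^{\sigma n}$ exceeds any fixed power of $N$.

*Step 2: reducing to the kernels $K_\zeta$.* A kernel $\sum_{j\le J}f_jZ_j$ is the average of $(\sum_{j\le J}f_j\zeta^{-j})K_\zeta$ over any circle centred at $0$. On the edges of $\Gamma$ we use $|\zeta|=\rho$, so that the scalar factor is $\lesssim N^{-1/3}$ by (7). On the edges of $\Gamma'$ we use $|\zeta|=\tau$, so that it is $\lesssim\beta$. On the other pairs we put $\zeta=0$.

For $y=\pm1$ we can write
$$(1+\zeta y)e^{\varphi y}=(\cosh\varphi+\zeta\sinh\varphi)(1+\zeta'y),\qquad|\zeta'|\le2(|\zeta|+|\varphi|).$$
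The first factor on the right is $1+O(\rho\sigma)=1+O(\tau^2)$, so its $n$th power has modulus $\lesssim1$.

Give a vertex the value $\alpha=\rho$ if it is covered by $\Gamma$, the value $\alpha=\tau$ if it is covered only by $\Gamma'$, and the value $\alpha=\sigma$ otherwise. Then the numbers $\zeta'$ satisfy the hypothesis of Proposition 4. Apply that proposition for each $z$, use $1/W(z)\lesssim1$, and apply Cauchy–Schwarz in $z$. The truncated term is then, in modulus,
$$\lesssim N^{-|\Gamma|/3}\beta^{|\Gamma'|}\sup_{p,p'}\Big(M^{c+2a}\,\mathbb E_zS_\alpha(F^p(z,\cdot))\Big)^{1/2}\Big(M^{c+2b}\,\mathbb E_zS_{\alpha'}(F^{p'}(z,\cdot))\Big)^{1/2}.\tag{15}$$
Here the numbers $\psi,\psi'$ have been added to the parameters $\varphi$, so $p,p'$ range over complex lists as in Proposition 3.

*Step 3: comparing with $\Phi_M$.* For all $j\ge0$ we have
$$(B\alpha)^j\lesssim Y_\alpha\Big(w(j)+\frac1M\Big),\qquad\text{where }Y_\sigma:=1,\quad Y_\tau:=\frac1\beta,\quad Y_\rho:=\Big(\frac M{\beta^2}\Big)^{1/3}.\tag{16}$$
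For $\alpha\in\{\sigma,\tau\}$ this is clear if $j\le m$, while for $j>m$ we have $(B\alpha)^j\le(B\tau)^m\lesssim1/M$.

For $\alpha=\rho$, define the real number $j_0\in[0,m]$ by $\beta\tau^{j_0}=1/M$. If $j\le j_0$, then
$$(B\rho)^j\le B^m(\rho/\tau)^{j_0}\tau^j=B^mY_\rho\,\beta\tau^j.$$
If $j\ge j_0$, then $(B\rho)^j\le B^m\rho^{j_0}=B^mY_\rho/M$. This proves (16).

Insert (16) in $S_\alpha$ and multiply out. Let $L\subseteq[a]$ be the set of positions where $1/M$ is chosen, and sum over the $X_i$ with $i\in L$ by (3). As $F$ is symmetric, we may move these positions next to $z$, which permutes $p$ to some list $p_L$. With $s=c+a$, Proposition 3 gives
$$M^{c+2a}\,\mathbb E_zS_\alpha(F^p(z,\cdot))\lesssim\prod_iY_{\alpha_i}\sum_{L\subseteq[a]}M^{2s-c-|L|}\|F_s^{p_L}\|^2_{c+|L|}\lesssim\Big(\prod_iY_{\alpha_i}\Big)\Phi_M .$$
The same holds on the other side. Substituting in (15) gives (14). ∎

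## 7. Proving positive semidefiniteness

From now on $M:=\beta^3N$ and $\Phi:=\Phi_M$.

### 7.1. The function $x_1$

**Proposition 6.** *There is a constant $C_1$ such that $Q_{x_1}(F)\ge-C_1^m\,N^{-2/75}\,\Phi$.*

**Proof.** Since $t=0$, only terms with $\Gamma'=\emptyset$ occur. If $\Gamma$ is not a matching, then $\nu\le2|\Gamma|-1$. Also $\nu\le2r$ and $\Phi_N\le\beta^{-6r}\Phi$. So Proposition 5, with $N$ in place of $M$, gives
$$|T|\lesssim N^{-1/6}\beta^{-2r/3}\Phi_N\le N^{-1/6}\beta^{-7r}\Phi=N^{-2/75}\Phi .$$
It therefore suffices to show that the terms where $\Gamma$ is a matching, possibly empty, have nonnegative sum.

For a tuple $y$, let $g(y)$ be the product of $g$ over its pairs. For $y\in E^s$ put
$$G_s(y):=\sum_{a=0}^{r-s}\frac{N^{s+a}}{a!}\,\mathbb E_{u\in E^a}F(y,u)g(y,u),\qquad\Theta_s:=\frac1{s!\,N^s}\,\mathbb E\,\frac{G_s(y)^2}{g(y)},$$
with $0/0:=0$. There are $\binom aj\binom bjj!$ matchings of size $j$ between $[a]$ and $[b]$. Averaging over the unmatched words, we find that the matching terms add up to
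$$\sum_{c+j\le r}\frac1{c!\,j!\,N^c}\ \mathbb E\Big[\frac{G_{c+j}(z,u)\,G_{c+j}(z,v)}{g(z)}\prod_{i=1}^j(g-1)(u_i,v_i)\Big].$$

Put $s=c+j$. The summand with $j=0$ is $\Theta_s$. For $j\ge1$, the $j$th tensor power of $g-1$ has operator norm at most $(nN)^{-j}$ by (1). Moreover $g(z,u)\le2^{rj}g(z)$. So the summand has modulus at most $\binom sj(2^r/n)^j\Theta_s$. The total is therefore at least
$$\sum_s\big(2-(1+2^r/n)^s\big)\Theta_s,$$
which is nonnegative for large $n$. ∎

### 7.2. The function $x_2$

**Proposition 7.** *There is a constant $C_2$ such that $Q_{x_2}(F)\ge C_2^{-m}\,\Phi$.*

**Proof.** Call a term *principal* if $\Gamma=\emptyset$ and $\Gamma'$ is a matching, possibly empty.

We first bound the other terms. We have $M/\beta^2=\beta N$, $\nu\le2|\Gamma|$ and $\nu'\le2|\Gamma'|$. If $\Gamma\ne\emptyset$, the factor in front of $\Phi$ in (14) is at most $\beta^{\nu/6}\le\beta^{1/3}$. If $\Gamma=\emptyset$ and $\Gamma'$ is not a matching, it is at most $\beta^{1/2}$. So the nonprincipal terms have total modulus $\lesssim\beta^{1/3}\Phi$. As $\beta^{-1/3}$ exceeds any fixed $C^m$, it suffices to show that the average of the sum of the principal terms is $\gtrsim\Phi$.

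On coloured tuples $(u,\gamma)$ of varying length, consider the kernel
$$\mathcal K_{t,\varphi}\big((u,\gamma),(v,\gamma')\big):=\exp\Big(\sum_{i,j}\varphi_{\gamma_i\gamma'_j}\langle u_i,v_j\rangle\Big)\sum_{\Gamma'\text{ matching}}\ \prod_{ij\in\Gamma'}t_{\gamma_i\gamma'_j}D(u_i,v_j).$$
For $\varphi\succeq0$, the exponent is a positive semidefinite kernel, monotone in $\varphi$. The sum over the matchings of size $l$ is $1/l!$ times the $l$th tensor power of $t\otimes D$, summed over the ordered choices of $l$ distinct positions on each side. So for $t\succeq0$ it is positive semidefinite and monotone in $t$. By (9),
$$\mathcal K_{t,\varphi}\succeq\mathcal K:=\mathcal K_{I,\,2\sigma I}\succeq0 .$$

For a tuple $z\in E^c$ with colouring $\gamma_0$, define a vector $\Psi$, indexed by the coloured tuples of length $a\le r-c$, by
$$\Psi(u,\gamma):=\frac1{a!}\Big(\frac M{|E|}\Big)^a\pi^\gamma F^p(z,u).$$
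Here $p$ is determined by $\gamma_0$ and $\gamma$. The sum of the principal terms equals
$$\sum_c\frac{M^c}{c!}\sum_{\gamma_0}\pi^{\gamma_0}\ \mathbb E_z\,\frac{\Psi^{\sf T}\mathcal K_{t,\varphi}\Psi}{W(z)} .$$
All summands are nonnegative. For a lower bound we replace $\mathcal K_{t,\varphi}$ by $\mathcal K$, keep only $\gamma_0=(1,\dots,c)$, and use $W(z)\lesssim1$.

Next we average over $\pi$. The vector $\Psi$ is a polynomial $\sum_\kappa\pi^\kappa\Psi_\kappa$ in $\pi$, of degree at most $r$. The monomials of degree at most $r$ have a positive definite Gram matrix with respect to the measure $\pi_1\cdots\pi_c\,d\pi$ on $[0,1]^r$. Hence, for a constant $\varepsilon>0$,
$$\int\pi_1\cdots\pi_c\ \Psi^{\sf T}\mathcal K\Psi\ d\pi\ \ge\ \varepsilon\sum_\kappa\Psi_\kappa^{\sf T}\mathcal K\Psi_\kappa .$$

We keep only the monomials $\pi^\kappa=\pi_{c+1}\cdots\pi_s$ with $c\le s\le r$. Put $a=s-c$. Such a monomial arises from $a!$ colourings. They contribute equally, since $F$ is symmetric and $\mathcal K$ is invariant under reordering a coloured tuple. Moreover, $\mathcal K$ only links words of equal colour. So
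$$\Psi_\kappa^{\sf T}\mathcal K\Psi_\kappa=M^{2a}\ \mathbb E_{u,v}\,F^p(z,u)F^p(z,v)\prod_{i=1}^ae^{2\sigma\langle u_i,v_i\rangle}\big(1+D(u_i,v_i)\big),$$
where $p=(t_{ij},\varphi_{ij})_{i<j\le s}$ consists of entries of the matrices $t$ and $\varphi$.

Now $e^{2\sigma\langle\cdot,\cdot\rangle}=(\cosh2\sigma)^nK_{\tanh2\sigma}\succeq K_\sigma\succeq1$, where $1$ is the all-ones kernel. Hence
$$e^{2\sigma\langle\cdot,\cdot\rangle}(1+D)\succeq K_\sigma+D.$$
With (11) this gives
$$M^c\,\mathbb E_z\Psi_\kappa^{\sf T}\mathcal K\Psi_\kappa\ge M^{2s-c}\|F_s^p\|_c^2 .$$

Finally we average over $t$ and $\varphi$. Then $p$ is uniform in the box used to define $\Phi$. Summing over $c$ and $s$ shows that the principal terms contribute $\gtrsim\Phi$, as required. ∎

**Proof of Theorem 2.** By Propositions 6 and 7,
$$2Q_x(F)\ge\Big(C_2^{-m}-\big(C_1\tau^{2/75}\big)^m\Big)\Phi .$$
The constants $C_1,C_2$ depend only on $r$, and $\Phi\ge0$. So $Q_x(F)\ge0$ for all $F$ once $\tau$ is small enough. The other properties of $x$ were noted in Section 5.2. ∎
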